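\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\sn}{\mathsf n}
\newcommand{\sm}{\mathsf m}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Mott's formula for the ac conductivity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mott's formula for the Anderson model at zero temperature. In every dimension $d$ and at every Fermi energy in the localized regime, the conductivity divided by $\nu^2\log^{d+1}(1/\nu)$ converges to an explicit constant as the frequency $\nu$ tends to zero. A constant magnetic field is allowed.

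The conductivity is carried by hybridized pairs of localized states, and we show that the two-level description of these pairs is asymptotically exact. The main difficulty is to count the pairs whose tunneling amplitude is within a bounded factor of $\nu$. We do this by proving a renewal theorem for the logarithm of the Green's function on $\Z^d$.

A key step is a result on the geometry of localization: tunneling across a shell of radius and width of order $n$ is carried by only $n^{1+o(1)}$ of its sites.
\end{abstract}
\maketitle

\section{Introduction}
We study how a disordered insulator absorbs energy from a slowly oscillating electric field. The electrons are independent, the temperature is zero, and the one-particle Hamiltonian is
\[
H=H_0+V\quad\text{on }\ell^2(\Z^d).
\]
Here $H_0$ is the nearest-neighbor hopping, possibly in a constant magnetic field, and $V$ is an i.i.d.\ potential. The Fermi energy $E_F$ lies in a mobility gap.

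The dc response of such a system is not dissipative. In two dimensions it consists of the Hall current, for which De Roeck, Elgart and Fraas \cite{DEF} justified the Kubo formula. The obstacle they had to overcome is the resonant hybridization of distant localized states. At a frequency $\nu>0$ the same mechanism produces dissipation, and this paper determines its leading asymptotics.

\subsection{Mott's argument}
Consider two localized states with energies near $E_F$, separated by a vector $x$. They form a two-level system with tunneling amplitude $t\approx e^{-|x|/\xi}$, where $\xi$ is a localization length. If $t\gg\nu$, the splitting is too large for absorption. If $t\ll\nu$, the dipole matrix element is too small. So the relevant $x$ fill a shell of radius $\xi\log(1/\nu)$ and thickness $\xi$. This led Mott \cite{Mott} to the law
\begin{equation}\label{eq:mott}
\sigma(\nu)\sim \sn^2\,\xi^{d+2}\,\nu^2\log^{d+1}(1/\nu),
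\end{equation}
with $\sn$ the density of states at $E_F$. A proof has to answer three questions.
\begin{enumerate}
\item Is the two-level picture valid on the rare events that matter?
\item What is $\xi$ when there is no transfer matrix?
\item How many $x$ have a tunneling amplitude comparable to a given $\nu$?
\end{enumerate}

Concerning (i), hybridization on all scales was proved for $d=1$ in \cite[Appendix A]{DEF}, where it is also noted that the two-level picture had no earlier rigorous version on $\Z^d$. Question (iii) is the hardest. The fluctuations of $\log t$ are expected to be much larger than the thickness of Mott's shell, so a law of large numbers for $\log t$ does not settle it. One must also exclude oscillations of the count as a function of $\log\nu$, which do occur for a deterministic amplitude such as $e^{-\sum_i|x_i|}$.

\subsection{Linear response theory}
We use the Kubo formula in the form derived by Klein, Lenoble and M\"uller \cite{KLM}. Let $\mathcal T(A)=\E\langle\delta_0,A\delta_0\rangle$ be the trace per unit volume and $\dot X_1=i[H,X_1]$. The formula
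\[
M(I\times I')=\mathcal T\big(\chi_I(H)\dot X_1\chi_{I'}(H)\dot X_1\big)
\]
defines a finite, positive, symmetric measure on $\R^2$. Off the diagonal put $d\Psi=(E-E')^{-2}dM$. The conductivity measure on $(0,\infty)$ and the average conductivity are
\begin{equation}\label{eq:kubo}
\Sigma(I)=\pi\int_{E\le E_F<E'}(E'-E)\,\chi_I(E'-E)\,d\Psi(E,E'),\qquad
\bar\sigma(\nu)=\frac{\Sigma((0,\nu])}{\nu}.
\end{equation}
The function $\sigma$ in \eqref{eq:mott} is the formal density of $\Sigma$.

\subsection{Microscopic derivation of Mott's formula}
We will show that the Green's function at $E_F$ decays like $e^{-\gamma(x)}$ for a deterministic norm $\gamma$ on $\R^d$ (Theorem \ref{thm:shape}). We will also see that the density of states
$\sn=\lim_{\eta\downarrow0}\pi^{-1}\,\E\im(H-E_F-i\eta)^{-1}(0,0)$
exists. Set
\[
\kappa=(d+2)\int_{\gamma(x)\le1}x_1^2\,dx\in(0,\infty).
\]

\begin{thm}\label{thm:main}
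Let $d\ge1$, and suppose that Assumptions \ref{as:model} and \ref{as:FM} below hold. Then
\[
\lim_{\nu\downarrow0}\ \frac{\bar\sigma(\nu)}{\nu^2\log^{d+1}(1/\nu)}=\frac{\pi}{12}\,\sn^2\kappa .
\]
\end{thm}

\begin{rem}\leavevmode
\begin{enumerate}
\item Equivalently, on every window $(\nu,(1+\delta)\nu]$ with fixed $\delta>0$, the mass of $\Sigma$ is asymptotically that of $\frac\pi4\sn^2\kappa\,\nu^2\log^{d+1}(1/\nu)\,d\nu$. We obtain no rate of convergence.
\item Assumption \ref{as:FM} is the usual definition of the localized regime. It holds at all energies when the disorder is large or $d=1$, and near spectral edges under standard conditions \cite{AM,AW}.
\item For a uniform single-site law and no magnetic field, $\sn>0$ in the interior of the spectrum \cite{Weg,HM}.
\item For $d=1$ we have $\gamma(x)=\gamma_1|x|$, with $\gamma_1$ the Lyapunov exponent, and the limit is $\pi\sn^2/(6\gamma_1^3)$.
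\end{enumerate}
\end{rem}

In the physics literature, \eqref{eq:mott} was derived by Berezinskii \cite{Ber} for weak disorder in one dimension, and by Kirsch, Lenoble and Pastur \cite{KLP} for strong localization. The closest rigorous result is that of \cite{KLM}: $\bar\sigma(\nu)\le C\nu^2\log^{d+2}(1/\nu)$. That paper questions whether Mott's shell should be a ball, and gives arguments in favor of the exponent $d+2$. Further properties of $\Sigma$ and $M$ are in \cite{KM,CGH}. We know of no lower bound on $\bar\sigma$ at low frequencies in the literature. Question (iii) has an analogue in first-passage percolation, namely the size of the boundary of the growing ball. There, Damron, Hanson and Lam \cite{DHL} obtained the expected order at most times.

Section \ref{sec:results} states the assumptions and four theorems on tunneling amplitudes. Section \ref{sec:green} collects estimates on the Green's function. Question (i) is answered in Section \ref{sec:two}. Section \ref{sec:shape} answers (ii), and (iii) for wide windows. Sections \ref{sec:fil} and \ref{sec:smooth} exclude oscillations, and Section \ref{sec:end} completes the proof.

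\section{Tunneling between localized states}\label{sec:results}
\subsection{Framework}
\begin{assumption}\label{as:model}
$H_0$ is self-adjoint, $|H_0(x,y)|=1$ for nearest neighbors, and $H_0(x,y)=0$ otherwise. Every translate of $H_0$ is gauge equivalent to $H_0$. The $V_x$ are i.i.d.\ with a compactly supported density $\rho$ of bounded variation.
\end{assumption}
\begin{assumption}[Fractional moment condition]\label{as:FM}
There are $q\in(0,1)$, $C,c>0$ and an open interval $J\ni E_F$ such that $\E|(H-z)^{-1}(x,y)|^q\le Ce^{-c|x-y|}$ for all $x,y$ and all nonreal $z$ with $\operatorname{Re}z\in J$.
\end{assumption}

Both assumptions are in force throughout. We take $\rho$ right-continuous and shift it so that $E_F=0$. We write $|x|$ for the maximum norm, $\Lambda_r(z)=\{x:|x-z|\le r\}$ and $A_n(z)=\Lambda_{4n}(z)\setminus\Lambda_n(z)$, omitting $z$ when $z=0$. The restriction of $H$ to $\Theta$ is $H^\Theta$. Its inverse, extended by zero, is $G^\Theta$, and $G=G^{\Z^d}$ is constructed in Section \ref{sec:green}.

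The symbols $\E_Q,\PP_Q$ refer to averaging over $V_Q=(V_x)_{x\in Q}$ with all other variables frozen. Estimates involving them hold almost surely, with deterministic constants. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-N})$ for every $N$. An event is \emph{negligible} at scale $n$ if its probability is $O(n^{-\infty})$. Its complement then holds \emph{with overwhelming probability} (w.o.p.).

Define
\begin{gather*}
T(x,y)=-\log|G(x,y)|,\qquad T(x)=T(0,x),\qquad a_y=V_y-G(y,y)^{-1},\\
\xi_y=\log\|G\delta_y\|,\qquad p_y(u)=e^{-2\xi_y}|G(u,y)|^2,\\
t_{yz}=e^{-\xi_y-\xi_z}|G(y,z)|,\qquad D_x=\sum_uu_1\big(p_x(u)-p_0(u)\big).
\end{gather*}
Changing $V_y$ to $a_y$ creates an eigenstate at the Fermi energy with probability density $p_y$. The tunneling amplitude between two such states is $t_{yz}$, and $D_x$ is their dipole length.

\subsection{Results}
\begin{thm}[Two-level reduction]\label{thm:two}
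Let $f_1,f_2\in C_c^\infty(\R)$ be real, with disjoint supports, and let $L=\log(1/\nu)$. Then
\[
\nu^{-2}\!\int f_1\Big(\frac E\nu\Big)f_2\Big(\frac{E'}\nu\Big)d\Psi=\sum_{x\ne0}\E\Big[\rho(a_0)\rho(a_x)D_x^2\,\Gamma\Big(\frac{t_{0x}}\nu\Big)\Big]+O(L^{-\infty}),
\]
where
\[
\Gamma(t)=\iint_{|e-e'|>2t}\frac{t^2f_1(e)f_2(e')}{|e-e'|\sqrt{(e-e')^2-4t^2}}\,de\,de' .
\]
\end{thm}

\begin{thm}[Shape theorem]\label{thm:shape}
There are a norm $\gamma$ on $\R^d$ and $\delta\in(0,1)$ such that, w.o.p.\ at scale $n$, $|T(x)-\gamma(x)|\le n^{1-\delta}$ for all $x\in\Lambda_n$.
\end{thm}

The core of the paper is the answer to question (iii).

\begin{thm}[Renewal theorem]\label{thm:ren}
If $\varphi\in C^1(\R)$ and $|\varphi(h)|+|\varphi'(h)|\le Ce^{-|h|}$, then
\[
\lim_{L\to\infty}L^{-d-1}\sum_{x\ne0}\E\big[\rho(a_0)\rho(a_x)D_x^2\,\varphi(L+\log t_{0x})\big]=\sn^2\kappa\int\varphi .
\]
\end{thm}

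Its proof uses the following description of the sites that take part in tunneling.

\begin{thm}[Tunneling filaments]\label{thm:fil}
Suppose that $\sn>0$, and let $b,\epsilon>0$. Uniformly in $x\notin\Lambda_{4n}$, w.o.p.\ at scale $n$,
\begin{equation}\label{eq:fil}
\#\big\{y:\ 2n\le|y|\le3n,\ |G(0,y)G(y,x)|\ge n^{-b}|G(0,x)|\big\}\le n^{1+\epsilon}.
\end{equation}
\end{thm}

\section{The Green's function at the Fermi energy}\label{sec:green}
\subsection{Basic identities}
We use the a priori bound of \cite{AM}, see also \cite{AW}:
\begin{equation}\label{eq:apr}
\E_{\{x,y\}}|(H^\Theta-z)^{-1}(x,y)|^s\le C_s,\qquad 0<s<1 .
\end{equation}
It holds for all $\Theta$ and nonreal $z$, and for real $z$ if $\Theta$ is finite. Together with the resolvent identity, Assumption \ref{as:FM} and the Cauchy--Schwarz inequality, it gives
\begin{equation}\label{eq:fv}
\E\big|\big((H-z)^{-1}-(H^{\Lambda_r}-z)^{-1}\big)(x,y)\big|^{q/2}\le Ce^{-cr},\qquad x\in\Lambda_{r/2},\ y\in\Lambda_r,\ \operatorname{Re}z\in J .
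\end{equation}
So the entries of $(H-i\eta)^{-1}$ as $\eta\downarrow0$, and those of $G^{\Lambda_r}$ as $r\to\infty$, converge in probability to the same Hermitian kernel $G$. It satisfies $HG\delta_y=\delta_y$ and
\begin{equation}\label{eq:dec}
\E|G(x,y)|^q\le Ce^{-c|x-y|}.
\end{equation}

For finite $Q$ let $G|_Q=\chi_QG\chi_Q$. Schur's formula reads
\begin{equation}\label{eq:schur}
\begin{gathered}
G|_Q=(V_Q-S_Q)^{-1},\qquad G=G^{Q^c}+\Phi_Q\,G|_Q\,\Phi_Q^*,\\
S_Q=\chi_Q(H_0G^{Q^c}H_0-H_0)\chi_Q,\qquad \Phi_Q=\chi_Q-G^{Q^c}H_0\chi_Q=G\chi_Q(V_Q-S_Q).
\end{gathered}
\end{equation}
Here $S_Q$ and $\Phi_Q$ do not depend on $V_Q$. The finite-volume matrices $S_Q$ are tight by \eqref{eq:apr}. Hence $G|_Q$ is invertible, and \eqref{eq:schur} and the bound \eqref{eq:apr} for $G$ and $G^{Q^c}$ pass to infinite volume.

In particular, $G(o,x)\det(V_Q-S_Q)$ is \emph{multi-affine} in $V_Q$, that is, affine in each variable. For $Q=\{y\}$ we get $G(y,y)=(V_y-a_y)^{-1}$ and
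\begin{equation}\label{eq:rank}
G(o,x)=G^{\{y\}^c}(o,x)+\frac{G(o,y)G(y,x)}{G(y,y)^2}\,G(y,y),
\end{equation}
where $a_y$, the first term and the fraction are independent of $V_y$.

Finally, if $W$ is finite, $o\in W$ and $x\notin W$, then $G(o,x)=(G[H,\chi_W]G)(o,x)$. This gives the \emph{flux inequality}
\begin{equation}\label{eq:flux}
|G(o,x)|\le\sum_{(y,y')\in\partial W}|G(o,y)G(y',x)|,
\end{equation}
where $\partial W$ is the set of edges between $W$ and $W^c$, taken with both orientations.

\subsection{Conditional estimates}
Write $\|Z\|_Q\le K$ if $\E_Qe^{|Z|/K}\le2$. This quantity obeys the triangle inequality and decreases when $Q$ grows.

\begin{lemma}\label{lem:poly}
Let $P\neq0$ be multi-affine in $V_Q$, and let $|P|_*$ be the largest modulus of a coefficient. Then $|P|\le C^{|Q|}|P|_*$ and $\|\log(|P|/|P|_*)\|_Q\le C|Q|$.
\end{lemma}
\begin{proof}
The upper bound holds since $V$ is bounded. Since $\rho$ is bounded too,
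$\PP(|AV_y+B|\le\eta\max(|A|,|B|))\le C\eta$ for all complex $(A,B)\ne0$. Write $P=AV_y+B$, keep the one of $A,B$ that contains the largest coefficient, and iterate.
\end{proof}

\begin{lemma}\label{lem:loc}
The following hold for all sites, all finite $Q$ and all $r\ge1$.
\begin{enumerate}
\item $\|(T(x,y)-T(x,z)-T(z,y))_+\|_{\Lambda_1(z)}\le C$.
\item If $|x-y|\le r$, then $\|T(x,y)\|_{\Lambda_{r+3}(x)}+\|T(o,x)-T(o,y)\|_{\Lambda_{r+3}(x)}\le Cr$.
\item $\|T(x,y)-\E_QT(x,y)\|_Q\le C|Q|$.
\item If $x\in\Lambda_{r/2}(z)$, then $\E_{\Lambda_{r+1}(z)\cup\{y\}}|G(x,y)-G^{\Lambda_r(z)}(x,y)|^{q/4}\le Ce^{-cr}$. Here $G$ may be replaced by $G^\Theta$ for a box $\Theta\supset\Lambda_{r+1}(z)$.
\item $\PP(|a_0-v|\le\eta)\le C\eta^c$ for all $v\in\R$ and $\eta>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $z\in\{x,y\}$ this is \eqref{eq:apr}. Otherwise \eqref{eq:rank} gives
\[
\frac{G(x,y)}{G(x,z)G(z,y)}=(V_z-a_z)\big(1+k(V_z-a_z)\big)
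\]
with $k$ independent of $V_z$. Each factor has a coefficient of modulus at least $(1+|a_z|)^{-1}$. Apply Lemma \ref{lem:poly}, and bound $a_z=S_{\{z\}}$ by \eqref{eq:apr}.

(ii) For $x=y$ use $G(x,x)^{-1}=V_x-a_x$. For neighbors $x,y$, let $Q$ consist of $x,y$ and their neighbors. Then $S_Q(x,y)=-H_0(x,y)$. So in Cramer's rule for $G(x,y)$, the numerator has a coefficient of modulus one, namely that of $\prod_{u\in Q\setminus\{x,y\}}V_u$. The denominator is at most $C(1+\|S_Q\|)^{|Q|}$. Lemma \ref{lem:poly} and \eqref{eq:apr} give $\|T(x,y)\|_{\Lambda_3(x)}\le C$. The general case follows from (i) along a lattice path. In particular, all entries of $G$ are almost surely nonzero.

(iii) $G(x,y)$ is a quotient of two multi-affine functions of $V_Q$.

(iv) Let $B=\Lambda_r(z)$. The difference equals $-\sum G^B(x,u)H_0(u,u')G(u',y)$, summed over $u\in B$ and $u'\notin B$. For these $u$, \eqref{eq:fv} and \eqref{eq:dec} give $\E|G^B(x,u)|^{q/2}\le Ce^{-cr}$, and $G^B$ depends only on $V_B$. Use the Cauchy--Schwarz inequality and \eqref{eq:apr}.

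(v) Let $Q$ be the set of neighbors of $0$. Then $a_0=\langle h,(V_Q-S)^{-1}h\rangle$, where $|h_u|=1$ and $S$ is the matrix $S_Q$ for $H^{\{0\}^c}$. For $u\in Q$, the polynomial $(a_0-v)\det(V_Q-S)$ has the coefficients $-v$ and $1+vS(u,u)$. One of them has modulus at least $(1+\|S\|)^{-1}$. Conclude as in (ii).
\end{proof}

By (v) and bounded variation,
\begin{equation}\label{eq:osc}
\E\sup_{|v-a_0|\le\eta}|\rho(v)-\rho(a_0)|\le C\eta^c .
\end{equation}
Let $a_y^r$ and $\xi_y^r$ be defined as $a_y$ and $\xi_y$, with $G^{\Lambda_r(y)}$ in place of $G$.

\begin{lemma}\label{lem:dos}
We have $\sn=\E\rho(a_0)$. If $\sn>0$, there are $R_0\ge4$, $c>0$ and a compact interval $I_0$, with $\rho\ge c$ near $I_0$, such that for $K_y=\Lambda_{R_0}(y)$ and all $r\ge R_0$,
\[
\PP_{K_y}(a_y\in I_0)\ge c,\qquad \PP_{K_y}(a_y^r\in I_0)\ge c .
\]
\end{lemma}
\begin{proof}
The quantity $\pi^{-1}\E_{\{0\}}\im(H-i\eta)^{-1}(0,0)$ is the Poisson integral of $\rho$ at a point that tends to $a_0$ in probability. By \eqref{eq:osc}, $\rho$ is almost surely continuous at $a_0$. This gives the formula. If $\sn>0$, choose $I_0$ with $\rho\ge c$ near $I_0$, such that $a_0$ lies in the middle third of $I_0$ with positive probability. By Lemma \ref{lem:loc}(ii),(iv), both $a_y$ and $a_y^r$ are close to $a_y^{R_0-1}$ in $\PP_{K_y}$-probability, uniformly, when $R_0$ is large. The last variable depends only on $V_{K_y}$.
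\end{proof}

We use the window functions
\[
\psi_{W,t}(y)=(1+|y-t|/W)^{-3},\qquad W\ge1,\qquad \psi_t=\psi_{1,t}.
\]
They satisfy $\int\psi_{W,t}=W$ and $\psi_{W,t}(y+h)\le(1+|h|/W)^3\psi_{W,t}(y)$.

\begin{lemma}[Decoupling]\label{lem:dcp}
If $\E_QZ^2\le K^2$, then $\E[|Z|\psi_t(T(x))]\le CK|Q|^6\,\E\psi_t(T(x))$.
\end{lemma}
\begin{proof}
Let $\bar T=\E_QT(x)$. By Lemma \ref{lem:loc}(iii), $\E_Q[|Z|\psi_t(T(x))]\le CK|Q|^3\psi_t(\bar T)$ and $\psi_t(\bar T)\le C|Q|^3\E_Q\psi_t(T(x))$.
\end{proof}

\section{Two-level reduction: proof of Theorem \ref{thm:two}}\label{sec:two}
\subsection{Assigning two sites to a pair of eigenfunctions}
The passage to finite volume follows \cite{KLM}. Put $f_i^\nu=f_i(\cdot/\nu)$ and $Y=-X_1^2/2$. The identity
\[
\mathcal T\big(i[f(H),X_1]\,i[g(H),X_1]\big)=\int\frac{f(E)-f(E')}{E-E'}\,\frac{g(E)-g(E')}{E-E'}\,dM
\]
holds for polynomials by cyclicity of $\mathcal T$, and for smooth functions by approximation. For $f_1^\nu,f_2^\nu$ it gives
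\[
\int f_1^\nu\otimes f_2^\nu\,d\Psi=\E\langle\delta_0,f_1^\nu(H)Yf_2^\nu(H)\delta_0\rangle .
\]
Let $\ell=\lceil L^2\rceil$ and $\Lambda=\Lambda_{4\ell}$. The Helffer--Sj\"ostrand formula, Assumption \ref{as:FM} and \eqref{eq:fv} give $\E|f_i^\nu(H)(0,x)|\le C\nu^{-2}e^{-c|x|}$, and $\E|(f_i^\nu(H)-f_i^\nu(H^\Lambda))(0,x)|\le C\nu^{-2}e^{-c\ell}$ for $x\in\Lambda$. So up to $O(\nu^\infty)$ the integral equals $\E w$, where
\[
w=\tr\big(\chi_0f_1^\nu(H^\Lambda)Yf_2^\nu(H^\Lambda)\big)=\sum_{i\ne j}f_1^\nu(E_i)f_2^\nu(E_j)\langle\phi_i,Y\phi_j\rangle\langle\phi_j,\chi_0\phi_i\rangle
\]
and $(E_i,\phi_i)$ are the eigenpairs of $H^\Lambda$. Insert the partition of unity
\[
1=\sum_{K=\{y,z\}\subset\Lambda}|\phi_i(y)\phi_j(z)-\phi_i(z)\phi_j(y)|^2
\]
to get $w=\sum_Kw_K$. By the Cauchy--Binet formula, $|w_K|\le C\ell^2\nu^2\det\im(H^\Lambda-i\nu)^{-1}|_K$. Minami's lemma \cite{Min}, in the form \cite[Lemma 1]{GV} that allows a magnetic field, bounds the integral of this determinant over $V_K\in\R^2$ by $\pi^2$. Hence
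\[
\E_K|w_K|\le C\ell^2\nu^2 .
\]
It therefore suffices to compute $\E_Kw_K$ outside an event that is negligible at scale $L$.

Let $B=\exp L^{1/4}$. By Section \ref{sec:green}, w.o.p.\ the following bounds hold for all $K$, all $u\in\Lambda_{2\ell}$ and all $u'\in\Lambda$:
\begin{equation}\label{eq:good}
\begin{gathered}
\|G^\Lambda\|,\ \|G^{\Lambda\setminus K}\|,\ |G^\Lambda(u',u')|^{-1}\le B,\qquad |(G^\Lambda-G)(u,u')|\le e^{-c\ell},\\
B^{-1-|u-u'|}\le|G(u,u')|\le Be^{-c|u-u'|}.
\end{gathered}
\end{equation}
Fix such a configuration. Denote the integration variables in $\E_K$ by $V_K'$, and the corresponding operator on $\Lambda$ by $H'$.

\subsection{The effective Hamiltonian}
Let $S,\Phi$ be given by \eqref{eq:schur} for $K\subset\Lambda$, and set
\[
N=\Phi^*\Phi,\qquad U=\Phi N^{-1/2},\qquad h=N^{-1/2}(V_K'-S)N^{-1/2}.
\]
Then $1\le N\le CB^2$, $U$ is an isometry, and $\chi_KU=N^{-1/2}$. At a nonreal energy $\zeta=O(\nu)$, the Schur complement is $V'_K-S-\zeta N+O(\nu^2B^3)$, and $\Phi$ changes by $O(\nu B^2)$. The Schur complement and $V'_K-S-\zeta N$ both have inverses bounded by $|\im\zeta|^{-1}$. Thus
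\[
(H'-\zeta)^{-1}=(H^{\Lambda\setminus K}-\zeta)^{-1}+U(h-\zeta)^{-1}U^*+O(\nu^2B^5|\im\zeta|^{-2}).
\]
The first term is analytic for $|\zeta|<1/B$. The Helffer--Sj\"ostrand formula gives
\begin{equation}\label{eq:eff}
f(H'/\nu)=Uf(h/\nu)U^*+O(\nu B^5),\qquad f\in C_c^\infty(\R).
\end{equation}

By interlacing, $H'$ has at most two eigenvalues in $(-1/B,1/B)$. So $w_K=w\det g(H'/\nu)|_K$, where $g\in C_c^\infty$ equals one on the supports of $f_1,f_2$. Hence
\begin{equation}\label{eq:wK}
w_K=(\det N)^{-1}\tr\big(U^*\chi_0U\,f_1(h/\nu)\,U^*YU\,f_2(h/\nu)\big)+O(\nu^{1/2}).
\end{equation}
If $w_K\neq0$, then $g(H'/\nu)$ is a projection of rank two, so $g(h/\nu)$ is invertible by \eqref{eq:eff}. Consequently both $w_K$ and the trace vanish unless
\begin{equation}\label{eq:supp}
\|V_K'-S\|\le C\nu B^2 .
\end{equation}
This set has measure at most $C\nu^2B^4$. We may therefore ignore errors $\varepsilon=O(e^{-c\sqrt L})$ in \eqref{eq:wK}.

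\subsection{Integration over the two sites}
Recall that $\Phi=G^\Lambda\chi_K(V_K-S)$ and $V_K-S=(G^\Lambda|_K)^{-1}$. If $y,z\notin\Lambda_\ell$, then $\chi_0U=O(\varepsilon)$. If $y\in\Lambda_\ell$ and $|y-z|\le\sqrt L$, then $|S(y,z)|\ge e^{-2L^{3/4}}$ by \eqref{eq:good}, and \eqref{eq:supp} is impossible.

There remains the case $y\in\Lambda_\ell$, $|y-z|>\sqrt L$. Then $\sum_u|G^\Lambda(u,y)G^\Lambda(u,z)|=O(\varepsilon)$. For the moment define $a_y,p_y,t_{yz}$ with $G^\Lambda$, and put $\alpha_y=\|G^\Lambda\delta_y\|^2/G^\Lambda(y,y)^2$. Up to errors $\varepsilon$,
\[
N=\operatorname{diag}(\alpha_y,\alpha_z),\qquad U^*\chi_uU=\operatorname{diag}(p_y(u),p_z(u)),\qquad S(y,y)=a_y,\quad S(z,z)=a_z .
\]
Substitute $V'_y=S(y,y)+\nu\alpha_ye_1$ and $V'_z=S(z,z)+\nu\alpha_ze_2$. The Jacobian $\nu^2\alpha_y\alpha_z$ cancels $\det N$. On \eqref{eq:supp}, up to an error $\varepsilon$ and conjugation by a diagonal unitary,
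\[
h/\nu=k:=\begin{pmatrix}e_1&t\\t&e_2\end{pmatrix},\qquad t=t_{yz}/\nu .
\]
Since $f_1f_2=0$, diagonal matrices $A,A'$ satisfy
\[
\tr(Af_1(k)A'f_2(k))=(A_{11}-A_{22})(A'_{11}-A'_{22})\,f_1(k)_{11}f_2(k)_{11}.
\]
Changing variables to the eigenvalues of $k$ gives
\begin{equation}\label{eq:Gam}
\iint f_1(k)_{11}f_2(k)_{11}\,de_1de_2=2\Gamma(t).
\end{equation}
In particular $\Gamma$ is smooth, has compact support, and is $O(t^2)$.

If $z\notin\Lambda_{2\ell}$, then $t=O(\varepsilon)$ and the term can be dropped. Otherwise \eqref{eq:good} and \eqref{eq:dec} let us return to the infinite-volume quantities, and \eqref{eq:osc} lets us replace $\rho(V'_y)\rho(V'_z)$ by $\rho(a_y)\rho(a_z)$. We obtain
\[
\frac{\E w}{\nu^2}=\sum_{y\ne z}\E\Big[\rho(a_y)\rho(a_z)\Gamma\Big(\frac{t_{yz}}\nu\Big)(p_y-p_z)(0)\sum_u\Big(-\frac{u_1^2}2\Big)(p_y-p_z)(u)\Big]+O(L^{-\infty}).
\]
Here the sum has been extended to all ordered pairs in $\Z^d$. The added terms total $O(L^{-\infty})$. Indeed, $\Gamma$ vanishes w.o.p.\ for $|y-z|\le\sqrt L$, and small moments of $t_{yz}$ and $p_y(u)$ decay exponentially by \eqref{eq:dec} and Lemma \ref{lem:loc}(ii). Finally, translate $y$ to the origin and use
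\[
-\tfrac12\sum_{o,u}(u_1-o_1)^2(p_0-p_x)(o)(p_0-p_x)(u)=D_x^2 .
\]
This proves Theorem \ref{thm:two}.\qed

\section{Large-scale geometry of tunneling}\label{sec:shape}
\subsection{Proof of Theorem \ref{thm:shape}}
We compare $T$ with a first-passage time and then use methods from that subject \cite{Kes,Tal,Ale,Tes}.

Let $\bar T=\E T$. By Lemma \ref{lem:loc} and \eqref{eq:dec}, $\bar T$ is even,
\[
\bar T(x+y)\le\bar T(x)+\bar T(y)+C,\qquad c|x|-C\le\bar T(x)\le C|x|+C .
\]
So $\gamma(x)=\lim_k\bar T(kx)/k$ exists and extends to a norm, and $\bar T\ge\gamma-C$.

Put $l=\log^2n$. W.o.p., all points of $\Lambda_{n^2}$ satisfy
\begin{equation}\label{eq:metric}
T(x,y)\le T(x,z)+T(z,y)+l,\qquad c|x-y|-l\le T(x,y)\le l(1+|x-y|).
\end{equation}
Let $l^2\le m\le n$ and $x\in\Lambda_n$. An \emph{$m$-chain} is a sequence $x=u_0,\dots,u_k\in\Lambda_m$ with $|u_{i+1}-u_i|\in\{m,m+1\}$. As long as $u_i\notin\Lambda_m$, we can apply \eqref{eq:flux} to $W=\Lambda_m(u_i)$. Together with \eqref{eq:metric} this yields a next point with
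\begin{equation}\label{eq:desc}
T(u_i,u_{i+1})+T(u_{i+1})\le T(u_i)+Cl .
\end{equation}
Each step lowers $T$ by at least $cm$. So we obtain an $m$-chain with $k\le C(T(x)+l)/m$.

\emph{Concentration.} Take $m=\lceil n^{1/(12d+10)}\rceil$. Give a step $(u,u')$ the weight $-\log|G^{\Lambda_{m^2}(u)}(u,u')|$, clipped to $[1,m^2]$. Let $\Theta$ be the least total weight of an $m$-chain. Then $\Theta\le Cnm$, so an optimal chain has at most $Cnm$ steps and stays in $\Lambda_{n^2}$. W.o.p.\ all weights there are within $1$ of $T(u,u')$, by Lemma \ref{lem:loc}(iv). In that case an optimal chain has at most $Cnl/m$ steps, and \eqref{eq:metric}, \eqref{eq:desc} give $|T(x)-\Theta|\le Cnl^2/m$.

An optimal chain repeats no point. It depends on at most $Cnm^{2d+1}$ variables, each of which enters at most $Cm^{2d}$ weights. Hence
\[
\Theta(V')\le\Theta(V)+\sum_z\alpha_z(V)\one_{V_z\ne V'_z},\qquad\sum_z\alpha_z(V)^2\le\mathsf v^2:=Cnm^{6d+5}\le Cn^{3/2}.
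\]
Under this condition, Talagrand's convex distance inequality \cite{Tal} bounds the probability of a deviation $\lambda$ from the median by $4e^{-\lambda^2/4\mathsf v^2}$. Lemma \ref{lem:loc}(ii) lets us pass to the mean. So for some $\delta_0>0$, w.o.p.\ $|T(x)-\bar T(x)|\le n^{1-\delta_0}$ on $\Lambda_n$.

\emph{The mean.} Let $n=|2x|$ and $m=\lceil n^{1-\delta_0/2}\rceil$. Apply \eqref{eq:desc} in a configuration where the last bound holds around every point of $\Lambda_{n^2}$. We get $2x=y_1+\dots+y_k$ with
\[
|y_i|\le m+1,\qquad k\le Cn/m,\qquad\sum\bar T(y_i)\le\bar T(2x)+Cn^{1-\delta_0/2}.
\]
Keep each $y_i$ independently with probability $\frac12$. The sum of those kept is at mean distance at most $Cm\sqrt k$ from $x$. Subadditivity gives $\bar T(x)\le\frac12\bar T(2x)+C|x|^{1-\delta_0/4}$. Iterating, $\bar T(x)\le\gamma(x)+C|x|^{1-\delta_0/4}$.\qed

\subsection{Level sets of bounded width}
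Theorem \ref{thm:shape} counts the $x$ with $T(x)\in(t,t+w]$ only when $w\gg t^{1-\delta}$. We now reach widths independent of $t$. The tool is Kneser's monotonicity for parallel sets \cite{Kne}, applied on every scale.

Extend $T$ to $\R^d$ by $T(x)=T(\lfloor x\rfloor)$. For $b\in\{0,1\}$ let
\[
\omega(x)=\gamma(x)^{1-d}\big(1+bx_1^2/\gamma(x)^2\big),\qquad \sm(I)=\int\omega(x)\,\PP(T(x)\in I)\,dx .
\]
By homogeneity, $\int\omega\one_{\gamma\in I}=\kappa_b|I|$ for $I\subset[0,\infty)$, where $\kappa_1-\kappa_0=\kappa$.

\begin{prop}\label{prop:level}
For all $t\ge0$ and $w\ge1$, $\ |\sm((t,t+w])-\kappa_bw|\le Cw^{1-\delta^2}$.
\end{prop}
\begin{proof}
By \eqref{eq:dec}, $\sm((-\infty,t])\le C(1+t_+)$. So $\mathcal E(t)=1+\sm(\psi_t)$ is finite. Let $w$ be large, $R=w^{1+\delta}$ and $h=R^{1-\delta}=w^{1-\delta^2}$. Let $C_1$ be a large constant. Theorem \ref{thm:shape} gives
\begin{equation}\label{eq:base}
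\sm(I)=\kappa_b|I|+O(h)\qquad\text{for intervals }I\subset[0,2C_1R].
\end{equation}
Let $I$ and $I'$ be intervals with lengths in $[w,2w]$, lying immediately to the left and to the right of a point $t\ge C_1R$. We claim that
\begin{equation}\label{eq:step}
\frac{\sm(I')}{|I'|}\le(1+Cw^{-\delta^2})\frac{\sm(I)}{|I|}+O(w^{-\infty})\mathcal E(t).
\end{equation}

\emph{Step 1.} Put $\tilde T=T-t+R$. The set $\mathcal A=\{u\in\Z^d:\tilde T(u)\le0\}$ is almost surely finite. Let $D(x)=\inf_{u\in\mathcal A}\gamma(x-u)$. Let $Q=\Lambda_{CR}(x)$ contain the $\gamma$-ball of radius $3R$ about $x\in\Z^d$. Call $x$ \emph{good} if, for all $u,u'\in Q$,
\[
|T(u,u')-\gamma(u-u')|\le Ch,\qquad T(u')\le T(u)+T(u,u')+h .
\]
With $Q'=\Lambda_{R^2+1}(x)$ we have $\PP_{Q'}(x\text{ is not good})=O(R^{-\infty})$. For the second condition this is Lemma \ref{lem:loc}(i). For the first, use Lemma \ref{lem:loc}(iv) to transfer Theorem \ref{thm:shape} to $G^{\Lambda_{R^2}(x)}$, which depends only on $V_{Q'}$. Then use it again, conditionally, to return to $G$.

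Call $x$ \emph{near} if $\tilde T(x)$ or $D(x)$ lies in $[R/2,3R/2]$. If $x$ is good and near, then
\begin{equation}\label{eq:huy}
|\tilde T(x)-D(x)|\le Ch .
\end{equation}
Indeed, $0\notin Q$, since otherwise $x\in\mathcal A$. If $D(x)\le2R$, a nearest point of $\mathcal A$ gives $\tilde T(x)\le D(x)+Ch$. If $0<\tilde T(x)\le2R$, apply \eqref{eq:flux} to the $\gamma$-ball of radius $\tilde T(x)+Ch$ about $x$. It produces a point of $\mathcal A$ at the boundary, so $D(x)\le\tilde T(x)+C'h$. These two implications prove \eqref{eq:huy}.

For near $x$ we have $|T(x)-t|\le2R+\max_{u\in Q}|T(u)-T(x)|$. Lemmas \ref{lem:dcp} and \ref{lem:loc}(ii) therefore give
\begin{equation}\label{eq:bad}
\PP(x\text{ is near and not good})\le O(R^{-\infty})\,\E\psi_t(T(x)).
\end{equation}

\emph{Step 2.} Define $\omega_R\le\omega$ by replacing $\gamma$ with $\max(\gamma,R)$ in $\omega$. This changes $\sm(I)$ and $\sm(I')$ by $O(R^{-\infty})$, and $|\nabla\log\omega_R|\le C/R$.

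Partition $\R^d$ into the $\gamma$-Voronoi cells of $\mathcal A$, breaking ties by a fixed order. By the triangle inequality, each cell is star-shaped about its center. Use polar coordinates in each cell. The image of $\omega_R\,dx$ under $D$ then has a density $j$ with
\[
j(r')\le\big(1+C(r'-r)/R\big)\,j(r),\qquad R/2\le r\le r'\le2R,
\]
because a ray that is in its cell at radius $r'$ is also there at radius $r$.

Now compare the average of $j$ over $I'-t+R$, enlarged by $Ch$, with its average over $I-t+R$, shrunk by $Ch$. Taking expectations and using \eqref{eq:huy} and \eqref{eq:bad} gives \eqref{eq:step}.

\emph{Step 3.} Starting from $(t,t+w]$, pass repeatedly to the adjacent interval of double length on the left, until \eqref{eq:base} applies. The errors in \eqref{eq:step} are summable, since $\mathcal E(t')\le(1+|t-t'|)^3\mathcal E(t)$. This gives an upper bound. Moving to the right gives a lower bound; that iteration also ends, since $R/w\to\infty$. Thus
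\[
|\sm((t,t+w])-\kappa_bw|\le Cw^{1-\delta^2}+Cw^{-1}\mathcal E(t).
\]
For one large fixed $w$, the numbers $m_k=\sm((k,k+1])$, $k\in\Z$, therefore satisfy
\[
m_k\le Cw+Cw^{-1}\sum_i(1+|i|)^{-3}m_{k+i}.
\]
The convolution on the right is a contraction both on bounded sequences and on sequences of linear growth. Iterating it shows that $m_k$ is bounded. So $\mathcal E$ is bounded, and the result follows.
\end{proof}

\section{Amplification and tunneling filaments}\label{sec:fil}
In this section and the next we assume $\sn>0$.

\subsection{Amplification}
A resonance at one site multiplies a tunneling amplitude by $g$, at a cost $g^{-1}$ in probability. This mechanism is central to \cite{AW2}. We improve the cost to $g^{-s}$ for every $s>0$, by repeatedly using the freedom to choose where an amplifying event takes place. The gain from that choice is suggested by Junk's bound on the critical moment of directed polymers \cite{Junk}.

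A \emph{monomial of degree $k$} is a product $F=\prod_{i=1}^k|G(o_i,x_i)|$. It \emph{crosses} $A_n(z)$ if $o_1\in\Lambda_n(z)$ and $x_1\notin\Lambda_{4n}(z)$, after reordering.

\begin{prop}\label{prop:amp}
Let $0<s\le1$ and $k,N\in\mathbb N$. If $F$ has degree $k$ and crosses $A=A_n(z)$, then
\begin{equation}\label{eq:A}
\PP_A(F\ge g\theta)\ge n^{-d-1}g^{-s}\,\PP_A(F\ge\theta)-O(n^{-\infty}),
\end{equation}
uniformly in $F$, $\theta>0$ and $1\le g\le n^N$.
\end{prop}
\begin{proof}
Let $\mathcal A(s)$ denote this assertion for all $k,N$. Given a scale $\ell$, call $y$ \emph{calm} if $\|G^{\Lambda_\ell(y)}|_{K_y}\|\le\ell^{5d}$. For $y'$ equal or adjacent to $y$, let $F_{yy'}$ be $F$ with its first factor replaced by $|G(o_1,y)G(y',x_1)|$.

Let $\mathcal B(s)$ be the following assertion. For each $k$ there is $a$ such that, for each $N$,
\begin{equation}\label{eq:B}
\PP_Q(F\ge g\theta)\ge\ell^{-a}g^{-s}\,\PP_Q(F_{yy'}\ge\theta,\ y\text{ calm})-O(\ell^{-\infty})
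\end{equation}
whenever $1\le g\le\ell^N$ and $Q=\Lambda_{4\ell}(y)$ contains no $o_i$ or $x_i$. It suffices to prove
\[
\mathcal B(1),\qquad \mathcal A(s)\Rightarrow\mathcal B(s),\qquad \mathcal B(s)\Rightarrow\mathcal A\big(\tfrac{4d+2}{4d+3}s\big).
\]

\emph{Step 1: resampling at a calm site.} Write $K=K_y$. Outside a $\PP_Q$-negligible event, a calm $y$ has $\|G|_K\|\le2\ell^{5d}$. Fix such a configuration and resample $V_K$, marking new quantities by a prime. Then
\[
|\det(V'_K-S_K)|\le C\ell^{5d|K|}|\det(V_K-S_K)| .
\]
Apply Lemma \ref{lem:poly} to the numerators. For any given $o,x$ we get $|G'(o,x)|\ge\ell^{-C}|G(o,x)|$ with probability $1-o(1)$. By Lemma \ref{lem:loc}(i),(ii), with probability $1-o(1)$,
\begin{equation}\label{eq:calm}
\min(F',F'_{yy})\ge\ell^{-C_k}F_{yy'},\qquad |G'(y,y)|\le\ell .
\end{equation}

\emph{Step 2: $\mathcal A(s)\Rightarrow\mathcal B(s)$.} The monomial $F_{yy'}$ has degree $k+1$ and crosses $A_\ell(y)$. Calmness does not depend on the potential in that annulus. Use $\mathcal A(s)$ there to raise the threshold for $F_{yy'}$ from $\theta$ to $\ell^{C_k}g\theta$, and then apply \eqref{eq:calm}.

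\emph{Step 3: $\mathcal B(1)$.} By Lemma \ref{lem:dos}, with probability at least $c/2$ the resampled configuration satisfies both \eqref{eq:calm} and $a'_y\in I_0$. Resample $V_y$ once more, and let $\tau$ be the new value of $G(y,y)$. For $g'\ge\ell$, the density of $\tau$ on $[g',2g']$ is at least $c/g'^2$.

By \eqref{eq:rank}, the factors of $F$ become $|A_i+B_i\tau|$, where
\[
|A_i|+|B_i|g'\ge|G'(o_i,x_i)|,\qquad |B_1|\ge\ell^{-2}|G'(o_1,y)G'(y,x_1)| .
\]
On half of $[g',2g']$, all factors are at least $c_k(|A_i|+|B_i|g')$. So with probability at least $c/g'$, the new $F$ is at least $c_k^kg'\ell^{-2-C_k}F_{yy'}$. Take $g'=\ell^{3+C_k}g$.

\medskip
For the last implication, assume $\mathcal B(s)$. Let $\ell=\lceil n^\eta\rceil$, with $\eta>0$ small in terms of $d,k,a$. Put $N_0=n^{d+1}$ and $g=N_0^{1/s}$. We consider sites with $2n\le|y-z|\le3n$.

\emph{Step 4: calm surfaces.} By \eqref{eq:apr}, a site fails to be calm with probability at most $C\ell^{-5d/2}$. These events are independent at distances above $2\ell$. By a union bound, w.o.p.\ no box of radius $2\ell^2$ centered in our region contains $\ell/5$ such sites at mutual distances above $2\ell$.

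Let $W_r$ be the set of sites joined to $\Lambda_r(z)$ by paths whose edges all have a non-calm endpoint. Then $W_r\subset\Lambda_{r+\ell^2}(z)$, and all edges of $\partial W_r$ have calm endpoints. Taking $r\in\ell^3\mathbb N$ gives $n/(2\ell^3)$ disjoint surfaces at distance more than $4\ell$ from all $o_i,x_i$. By \eqref{eq:flux}, $\sum F_{yy'}\ge F$ on each of them. So, w.o.p., $F\ge\theta$ implies
\begin{equation}\label{eq:many}
\sum_{y,y'}\ \sum_{u}u\,\one(F_{yy'}\ge u\theta,\ y\text{ calm})\ge cn/\ell^3 .
\end{equation}
Here $u$ runs over the powers of two in $[n^{-2d},1]$, and $y$ over the sites to which \eqref{eq:B} applies.

\emph{Step 5: a rare local event that amplifies.} Fix such a $y$. Let $Q=\Lambda_{4\ell}(y)$ and $\hat G=G^{\Lambda_{\ell^2}(y)}|_Q$. Define $\hat F$ by replacing $G|_Q$ with $\hat G$ in the expression \eqref{eq:schur} for each factor of $F$. By \eqref{eq:apr} and Lemma \ref{lem:loc}, w.o.p.
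\[
\|G|_Q-\hat G\|\le e^{-c\ell^2},\qquad\|\Phi_Q^*\delta_{o_i}\|\,\|\Phi_Q^*\delta_{x_i}\|\le e^{\ell^{3/2}}|G(o_i,x_i)| .
\]
Hence $F/2\le\hat F\le2F$ w.o.p. Given the potential outside $Q$, $\hat F$ is the modulus of a linear function of the vector $(1,\hat G)^{\otimes k}\in\mathbb C^D$, where $D\le\ell^{3dk}$.

Attach to $y$ a further $N_0-1$ independent copies of $V_Q$, and include them in $\PP_Q$ and $\PP_A$. We then have $N_0$ such vectors. Among them select a basis of their span of maximal volume, breaking ties uniformly at random. By Cramer's rule, as in Auerbach's lemma, each of the $N_0$ vectors is a combination of the selected ones with coefficients of modulus at most one.

Let $E_y$ be the event that the actual $V_Q$ is selected. It depends only on $V_{\Lambda_{\ell^2}(y)}$ and the auxiliary variables at $y$. By exchangeability, $\PP_Q(E_y)\le D/N_0$, and for every $\theta'$
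\[
\PP_Q(E_y,\ \hat F\ge\theta'/D)\ge\frac{1-(1-\PP_Q(\hat F\ge\theta'))^{N_0}}{N_0}\ge\tfrac12\min\big(N_0^{-1},\PP_Q(\hat F\ge\theta')\big).
\]
Take $\theta'=g\theta/2$, and use \eqref{eq:B} with threshold $u\theta$ and gain $g/u$. Since $u^s\ge u$,
\begin{equation}\label{eq:Ey}
\PP_A\Big(E_y,\ F\ge\frac{g\theta}{4D}\Big)\ge\frac{u}{2\ell^aN_0}\PP_A(F_{yy'}\ge u\theta,\ y\text{ calm})-O(n^{-\infty}).
\end{equation}

\emph{Step 6: summation.} The probability that $\ell$ of the events $E_y$ occur at mutual distances above $2\ell^2$ is at most $(Cn^dD/N_0)^\ell$. So w.o.p.\ at most $C\ell^{2d+1}$ of them occur. Sum \eqref{eq:Ey} over $y,y',u$ and use \eqref{eq:many}. For small $\eta$ this yields
\[
\PP_A\big(F\ge n^{(d+3/4)/s}\theta\big)\ge n^{-d-1/2}\,\PP_A(F\ge\theta)-O(n^{-\infty}).
\]
A bounded number of iterations gives $\mathcal A(\frac{4d+2}{4d+3}s)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fil}}
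We need a conditional version that tolerates a small change of measure. Let $\mathcal M=\{y:2n\le|y|\le3n\}$.

\begin{prop}\label{prop:fil}
Let $\PP'=h\,\PP_{A_n}$ be a probability measure whose density changes by at most a factor $2$ when at most $n^{1/5}$ variables are changed. Then \eqref{eq:fil} holds w.o.p.\ under $\PP'$, uniformly in $h$ and $x\notin\Lambda_{4n}$.
\end{prop}
\begin{proof}
Estimates under $\PP_Q$, with $Q\subset A_n$ and $|Q|\le n^{1/5}$, hold under $\PP'$ up to a factor $2$. Assume $\epsilon<1$, fix $N$, and put $f=G(0,x)$ and $F_y=|G(y,x)G(0,y)|$. By Lemma \ref{lem:loc}(i), $\max_{\mathcal M}F_y\le n^{C_N}|f|$ with probability at least $1-n^{-N}$.

Let $g=4n^{b+C_N}$. Choose $s$ with $g^s\le n^{\epsilon/10}$. Take $\ell=\lceil n^\eta\rceil$ and $l=\ell^{d+1}$, with $\eta$ so small that $l^{2d}\le n^{\epsilon/10}$. Let $\mathcal S$ be the part in $\mathcal M$ of a coset of $l^2\Z^d$. Given $j\in\Z$, $\theta>0$ and integers $0\le i\le m$, define
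\begin{align*}
\mathcal S_i^-&=\{y\in\mathcal S:\ |T(y)-j|\le(i+1)l,\ F_y\ge2^{-i}\theta\},\\
\mathcal S_i^+&=\{y\in\mathcal S:\ |T(y)-j|\le(3m-i)l,\ F_y\ge2^{i}g\theta\},
\end{align*}
and let $E_i=\{|\mathcal S_i^-|\ge n^{\epsilon/2},\ |\mathcal S_i^+|\le i\}$.

By Lemma \ref{lem:loc}(ii), w.o.p.\ the values of $T$ on $\mathcal M$ lie in at most two intervals of length $Cn\log^2n$. So if \eqref{eq:fil} fails, then $E_0$ holds for some $\mathcal S$, some $j$, and a power of two $\theta$ close to $n^{-b}|f|$. Only polynomially many $(j,\theta)$ need be considered. Indeed $h\le e^{Cn^d}$, so by Lemma \ref{lem:loc}(iii), $T(y)$ and $T(x)$ are w.o.p.\ within $n^{3d}$ of their $\E_{A_n}$-means. Since $m$ is arbitrary, it suffices to prove
\begin{equation}\label{eq:inj}
\PP'(E_i)\le C_mn^{-\epsilon/4}\,\PP'(E_{i+1})+O(n^{-\infty}),\qquad i<m .
\end{equation}

Fix $y\in\mathcal S$. Let $V,V'$ agree outside $A=A_\ell(y)$ and be independent samples of $\PP_A$ inside. By the resolvent identity and Lemma \ref{lem:loc}(ii)--(iv), w.o.p.\ $|T'(y)-T(y)|\le l$ and, for all $z\in\mathcal S\setminus\{y\}$,
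\[
|G'(0,z)-G(0,z)|\le e^{-cl^2}|G(0,y)|,\qquad|G'(z,x)-G(z,x)|\le e^{-cl^2}|G(y,x)| .
\]
Suppose that $V\in E_i$ and $y\in\mathcal S_i^-\setminus\mathcal S_i^+$, so that $F_y<2^ig\theta$. If $T(z)$ or $T'(z)$ is within $3ml$ of $j$, it follows that
\[
|T'(z)-T(z)|\le1,\qquad|F'_z-F_z|\le e^{-cl^2/2}(F_z+\theta).
\]
So if also $F'_y\ge2^{i+1}g\theta$, then $V'\in E_{i+1}$ and $y\in\mathcal S^+_{i+1}(V')$.

Set $\alpha=\PP_A(E_i,\,y\in\mathcal S_i^-\setminus\mathcal S_i^+)$ and $\beta=\PP_A(E_{i+1},\,y\in\mathcal S_{i+1}^+)$. We have shown that
\[
\alpha\,\PP_A(F_y\ge2^{i+1}g\theta)\le\alpha\beta
\]
up to a term of negligible mean. By Proposition \ref{prop:amp} at scale $\ell$, the probability on the left is at least $c_mn^{-\epsilon/5}\alpha-O(n^{-\infty})$. Hence $\alpha\le C_mn^{\epsilon/5}\beta$ up to a term of negligible mean. Averaging and summing over $y$ gives
\[
(n^{\epsilon/2}-i)\,\PP'(E_i)\le C_mn^{\epsilon/5}(i+1)\,\PP'(E_{i+1})+O(n^{-\infty}),
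\]
which implies \eqref{eq:inj}.
\end{proof}

\section{Smoothing by resonances}\label{sec:smooth}
We now show that the law of $\log|G(0,x)|$ is, locally, almost a convolution with a very wide exponential. Write $\phi\prec\psi_{W,t}$ if $\phi$ is Lipschitz and $|\phi|+|\phi'|\le4\psi_{W,t}$. For a positive measure $\sd$, let $\sd^s$ be its convolution with $e^{-sh}\one_{h\ge0}$. Note that
\begin{equation}\label{eq:ds}
\sd^s(\psi_{W,t})\ge c\min(W,1/s)\,\sd(\psi_{W,t}).
\end{equation}

\begin{prop}\label{prop:smooth}
For every small $s>0$ there is $\epsilon>0$ such that the following holds for large $n$. Let $x\notin\Lambda_{4n}$, and let $\mu$ be the law of $\log|G(0,x)|$ under $\PP_{A_n}$. There is a positive measure $\sd$ such that
\[
|\mu(\phi)-\sd^s(\phi)|\le C\sd(\psi_{W,t})+n^{-5\epsilon}\mu(\psi_{n^{4\epsilon},t})+n^{-3d}
\]
for all $t\in\R$, $1\le W\le n^{4\epsilon}$ and $\phi\prec\psi_{W,t}$. The constant $C$ is absolute.
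\end{prop}

\subsection{Multi-affine functions of heavy-tailed variables}
Let $\lambda_1,\dots,\lambda_J$ be i.i.d.\ with density $\varpi(\lambda)\propto e^{-s\lambda}$ on $[\lambda_-,\lambda_+]$, where $s\le1/24$ and $\lambda_+\ge\lambda_-+1$. Let $\zeta_0\ne0$ be a constant, and let $\zeta_j=B_je^{\lambda_j}$, with $B_j$ multi-affine in $e^{\lambda_1},\dots,e^{\lambda_{j-1}}$. For $0<\eta<1$ put
\begin{gather*}
Y=\sum_{j\ge0}|\zeta_j|^{1/2},\qquad Z=\Big|\sum_{j\ge0}\zeta_j\Big|^{1/2}+\eta Y,\qquad X=2\log Z,\qquad v=(Y/Z)^{1/2},\\
w_j=\frac{|\zeta_j|^{1/2}}Y,\qquad \mathsf e=\eta+\eta^{-1/2}\Big(\one_{w_0>2/3}+\sum_{j:\,\lambda_j>\lambda_+-1}w_j\Big).
\end{gather*}
Thus $X$ is a regularization of $\log|\sum\zeta_j|$, and $v\le\eta^{-1/2}$ measures cancellation. The constants in the next lemma do not depend on $J$.

\begin{lemma}\label{lem:abs}
There is a finite positive measure $\sd$ such that, whenever $\phi\prec\psi=\psi_{W,t}$,
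\[
|\E\phi(X)-\sd^s(\phi)|+\E\big[|v-1|\psi(X)\big]\le C\sd(\psi)+C_s\,\E[\mathsf e\,\psi(X)] .
\]
\end{lemma}
\begin{proof}
Let $v_j=vw_j$ and $\mathsf t=\sum_{i<j}w_iv_j$. We have $Z/Y\ge2\max w_j-1\ge1-4\sum_{i<j}w_iw_j$, so $-\eta\le v-1\le4\mathsf t$. Also $v_0\le3\mathsf t$ if $w_0\le2/3$. Hence
\[
|v-1|+\Big|1-\sum_{j\ge1}v_j\Big|\le C(\mathsf t+\mathsf e).
\]
Fix $j\ge1$ and all variables except $\lambda=\lambda_j$. We will find $m\ge0$ and $y\in\R$, independent of $\phi$ and $\psi$, such that
\begin{multline}\label{eq:onevar}
\Big|\int v_j\phi(X)\varpi\,d\lambda-m\int_0^\infty e^{-sh}\phi(y+h)\,dh\Big|+\int v_j\sum_{i<j}w_i\,\psi(X)\varpi\,d\lambda\\
\le Cm\psi(y)+C_s\int_{\lambda_+-1}^{\lambda_+}v_j\psi(X)\varpi\,d\lambda .
\end{multline}
The lemma then follows with $\sd=\sum_j\E[m\delta_y]$. We may assume $B_j\neq0$.

Both $Y$ and $Z$ have the form $\sum_i|\alpha_i+\beta_ie^\lambda|^{1/2}$. For $Y$, put $Y_0=\sum|\alpha_i|^{1/2}$, $Y_1=\sum|\beta_i|^{1/2}$ and $\bar Y=Y_0+Y_1e^{\lambda/2}$. Then
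\[
|Y-Y_1e^{\lambda/2}|\le Y_0,\qquad\int_I(\bar Y/Y)^{3/2}d\lambda\le C\quad\text{for }|I|=1 .
\]
The second bound is elementary for one term. It extends to sums by Jensen's inequality, since the share of each term in $\bar Y$ varies by a bounded factor on $I$. The same holds for $Z$.

Put $\bar v=|\zeta_j|^{1/2}(\bar Y\bar Z)^{-1/2}$ and $\bar X=2\log\bar Z$. By the last bounds, the integrals of $v_j\psi(X)$ and $\bar v\psi(\bar X)$ over any unit interval are comparable. Moreover,
\[
0\le\bar X'\le1,\qquad(\log\bar v)'=\tfrac14\big(Y_0/\bar Y+Z_0/\bar Z\big).
\]
Let $\lambda^*$ be the least $\lambda\ge\lambda_-$ with $Y_1e^{\lambda/2}\ge2Y_0$ and $Z_1e^{\lambda/2}\ge2Z_0$. On $[\lambda_-,\lambda^*)$ we have $(\log\bar v)'\ge1/12$, so $\bar v\varpi$ grows there at rate at least $1/24$. If $\lambda^*>\lambda_+-1$, this already gives \eqref{eq:onevar} with $m=0$.

Otherwise set
\[
v_\infty=|B_j|^{1/2}(Y_1Z_1)^{-1/2},\qquad m=v_\infty\varpi(\lambda^*),\qquad y=2\log Z_1+\lambda^* .
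\]
By the same growth, the range $\lambda<\lambda^*$ contributes at most $Cm\psi(y)$. For $h=\lambda-\lambda^*\ge0$,
\[
v_j=v_\infty\big(1+O(e^{-h/2})\big),\qquad X=y+h+O(e^{-h/2}),\qquad\sum_{i<j}w_i\le Y_0/Y\le e^{-h/2}.
\]
These errors also contribute at most $Cm\psi(y)$. The part $h>\lambda_+-\lambda^*$ of the $h$-integral is bounded by the last term of \eqref{eq:onevar}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}
We generate the disorder by switching on sparse resonances one at a time. Their strengths will be the variables $e^{\lambda_j}$. The strengths must be cut off, and Proposition \ref{prop:fil} makes the cutoff harmless.

Write $f=G(0,x)$. With $\epsilon$ to be chosen below, set
\[
\ell=\lceil\log^3n\rceil,\qquad\lambda_-=\tfrac14\log n,\qquad\lambda_+=\tfrac12\log n,\qquad\mathsf r=n^{-1+\epsilon}.
\]

\emph{Step 1: the process.} Mark the sites of $\mathcal M$ independently with probability $\ell^{-d}$. A marked site is \emph{active} if there is no other mark within distance $3\ell$. Let $\mathcal K$ be the union of the boxes $K_y$ over active $y$. Sample $V$ on $A_n\setminus\mathcal K$ from its usual law.

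For active $y$ define a law $\rho_y^1$ on $V_{K_y}$ as follows. Sample $V_{K_y\setminus\{y\}}$ conditioned on $a_y^\ell\in I_0$, and put $V_y=a_y^\ell+e^{-\lambda}$ with an independent $\lambda$ of density $\varpi$. Then
\[
\tau_y:=G^{\Lambda_\ell(y)}(y,y)=e^\lambda .
\]
By Lemma \ref{lem:dos}, $\rho_y^1\le Cn^{1/2}\rho^{\otimes K_y}$. So $\rho^{\otimes K_y}=(1-\mathsf r)\rho_y^0+\mathsf r\rho_y^1$ for a probability law $\rho_y^0$.

Start each active box from $\rho_y^0$. Independently with probability $\mathsf r$, switch it to a sample of $\rho_y^1$ at a uniform time in $[0,1]$. We call a switch a \emph{step}; each unswitched box makes one at a rate in $[\mathsf r,2\mathsf r]$. This defines $V(\theta)$ for $0\le\theta\le1$, and $V(1)$ has law $\PP_{A_n}$.

Given the marks, $V(\theta)$ has density $\prod_yh_y$ with respect to $\PP_{A_n}$, where $h_y=1+O(n^{-1/4})$ depends only on $V_{\Lambda_\ell(y)}$. So Proposition \ref{prop:fil} and the local estimates apply at each time. They then apply along the whole path, at the cost of a factor $Cn^d$ in probability, by counting the steps made from a configuration that violates them.

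\emph{Step 2: the multi-affine structure.} Put
\[
\tilde f=f\,(\det G|_{\mathcal K})^{-1}\prod_{y\text{ active}}\det G^{\Lambda_\ell(y)}|_{K_y}.
\]
The product of the first two factors is multi-affine in $V_{\mathcal K}$. The determinant at $y$ is $\tau_y=(V_y-a_y^\ell)^{-1}$ times a quantity independent of $V_y$. So $\tilde f$ is multi-affine in the $\tau_y$.

W.o.p., $G|_{\mathcal K}$ is within $e^{-c\ell}$ of the direct sum of the local blocks, and these have inverses bounded by $e^{\log^2n}$. Hence $\tilde f=f(1+O(e^{-c\ell}))$.

Number the steps in time order. Let $f_j,\tilde f_j$ be the values after step $j$, whose strength is $e^{\lambda_j}$. Write
\[
\zeta_0=\tilde f_0,\qquad\tilde f_j-\tilde f_{j-1}=\alpha_j+\zeta_j,\qquad\zeta_j=B_je^{\lambda_j},
\]
with $\alpha_j,B_j$ independent of $\lambda_j$. Lemma \ref{lem:abs} applies conditionally on everything except the $\lambda_j$. Let $\sd$ be the mean of the resulting measure. It remains to bound $\mathsf e$ and to compare $X$ with $\log|f(V(1))|$.

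\emph{Step 3: the size of a step.} For $y\in\mathcal M$ let $K_y^+=\Lambda_{R_0+3}(y)$. Let $\bar g,\bar g',\bar f_y$ be the geometric means of $|G(0,y)|$, $|G(y,x)|$, $|f|$ under $\PP_{K_y^+}$, and put $\bar p_y=\bar g\bar g'/\bar f_y$. These do not depend on $V_{K_y^+}$, and $\bar p_y\le C$ by Lemma \ref{lem:loc}(i). Let $\Delta_y\ge1$ be the least number such that
\[
|G(0,u)|/\bar g,\quad|G(u,x)|/\bar g'\quad(u\in K_y),\qquad|f|/\bar f_y,\qquad|G(y,y)|
\]
all lie in $[\Delta_y^{-1},\Delta_y]$. By Lemma \ref{lem:loc}, $\|\log\Delta_y\|_{K_y^+}\le C$.

For a step at $y$, let $V''$ be the configuration after the step, with $V_y$ replaced by a fresh sample of $\rho$. Let $\Delta$ be the larger of $\Delta_y$ before the step and $\Delta_y(V'')$. Given the marks and the potential outside $K_y^+$, both configurations have bounded density with respect to $\PP_{K_y^+}$. We claim that, w.o.p.,
\begin{equation}\label{eq:size}
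\frac{|\alpha_j|}{|f_{j-1}|}\le C\Delta^4\bar p_y+e^{-c\ell},\qquad
\Delta^{-5}\bar p_y-e^{-c\ell}\le\frac{|B_j|}{|f_{j-1}|}\le\Delta^5\bar p_y+e^{-c\ell}.
\end{equation}
Indeed, by \eqref{eq:rank}, $f_j$ is affine in the new $G(y,y)=e^{\lambda_j}+O(e^{-c\ell})$. Its slope is $B=G''(0,y)G''(y,x)/G''(y,y)^2$, and its constant term is $f''-BG''(y,y)$. The resolvent identity gives $|f''-f_{j-1}|\le C\Delta^2\bar g\bar g'$. This proves \eqref{eq:size} for the coefficients of $f_j-f_{j-1}$. To pass to $\tilde f$, compare the two affine functions at $\lambda_j$ and at an independent copy of it. W.o.p.\ the two strengths differ by at least $e^{-\log^2n}$.

Discard an event of probability $O(n^{-8d})$, so that all the w.o.p.\ statements hold and all $\Delta_y,\Delta$ are at most $n^{C}$ along the path. Call a site or step \emph{relevant} if $\bar p_y\ge n^{-b}$. We choose $b$ so large that the other steps satisfy
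\begin{equation}\label{eq:irr}
|\alpha_j|+|\zeta_j|\le n^{-10d}|f_{j-1}| .
\end{equation}
By Proposition \ref{prop:fil}, there are never more than $n^{1+\epsilon}$ relevant sites. So w.o.p.\ there are at most $n^{3\epsilon}$ relevant steps, each changing $\log|f|$ by $O(\log n)$. Also $\eta Y\le Z\le2Y$. It follows that $X$, and all the values of $\log|f|$ and $\log\bar f_y$ along the path, lie within $W_1=n^{4\epsilon}$ of each other. The function $\psi_{W_1,t}$, evaluated at any of them, is therefore comparable to
\[
\Omega:=\psi_{W_1,t}\big(\log|f(V(1))|\big).
\]

\emph{Step 4: two rare events.} Call a site or step \emph{typical} if $\Delta_y\le n^{1/100}$ or $\Delta\le n^{1/100}$, respectively. Given the potential outside $K_y^+$, this fails with probability at most $Cn^{-c_0}$, where $c_0>0$ does not depend on $\epsilon$. Also $\PP(\lambda_j>\lambda_+-1)\le Cn^{-s/4}$. Fix
\[
\epsilon=\tfrac1{200}\min(c_0,s/4).
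\]
Call an event $E$ \emph{rare} if $\E[\Omega\one_E]\le Cn^{-100\epsilon}\E\Omega+Cn^{-5d}$.

The first rare event is that some relevant step is atypical or has $\lambda_j>\lambda_+-1$. To see this, sum the step rates over $y$, replacing $\Omega$ by $\psi_{W_1,t}(\log\bar f_y)$. This weight and relevance do not depend on $V_{K_y^+}$. The result is at most $C\mathsf r\,n^{1+\epsilon}n^{-200\epsilon}\E\Omega+Cn^{-5d}$.

The second is that no step has $\bar p_y\ge n^{-1/8}$. Call a time favorable if at most $n/10$ relevant sites are atypical. By the same computation and Markov's inequality, the favorable times have measure at least $\frac12$ outside a rare event. By \eqref{eq:flux},
\[
1\le C\sum_{|y|\in\{r,r+1\}}\Delta_y^3\,\bar p_y,\qquad2n\le r<3n .
\]
At a favorable time, for half of these $r$ the sum contains at most $10n^\epsilon$ relevant sites, all typical. So there are at least $n/4$ typical sites with $\bar p_y\ge n^{-1/8}$. They have not been switched, since $|G(y,y)|\le n^{1/100}$.

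Choose $cn\ell^{-d}$ of them at mutual distances above $6\ell$, as a function of $V(\theta)$ alone. Given $V(\theta)$ and the marks outside $\Lambda_{3\ell}(y)$, a site $y$ is active with probability at least $c\ell^{-d}$, by the form of the density in Step 1. So w.o.p.\ $cn\ell^{-2d}$ of the chosen sites are active. The integrated rate of steps with $\bar p_y\ge n^{-1/8}$ is then at least $n^{\epsilon/2}$. The probability of this together with the absence of such a step is at most $e^{-n^{\epsilon/2}}$. This proves the claim.

\emph{Step 5: conclusion.} Outside the two rare events, \eqref{eq:size} gives $|\alpha_j|\le n^{-1/8}|\zeta_j|$ for relevant steps. With \eqref{eq:irr} and $\sum|\zeta_j|\le Y^2$, we get
\[
\max_j|\tilde f_j|\le3Y^2,\qquad\sum_j|\alpha_j|\le2n^{-1/8}Y^2,\qquad\sum_{j:\,\lambda_j>\lambda_+-1}w_j\le Cn^{-4d}.
\]
A step with $\bar p_y\ge n^{-1/8}$ has $|\zeta_j|\ge|\tilde f_{j-1}|$. Hence $|\zeta_0|\le\sum_{i\ge1}(|\zeta_i|+|\alpha_i|)$, and so $w_0\le2/3$. With $\eta=n^{-50\epsilon}$ it follows that
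\[
\E[\mathsf e\,\psi_{W_1,t}(X)]\le C\eta\,\E\Omega+Cn^{-4d}.
\]

Apply Lemma \ref{lem:abs} with $\phi=\psi_{W_1,t}$. For small $s$, \eqref{eq:ds} absorbs the term $C\sd(\psi_{W_1,t})$. We obtain $\E[v\psi_{W_1,t}(X)]\le C_s(\E\Omega+n^{-4d})$. So the event $v>\eta^{-1/4}$ has $\Omega$-weight at most $C_s(\eta^{1/4}\E\Omega+n^{-4d})$.

Outside this event and the rare ones, $Y\le\eta^{-1/2}Z$. Then $|f(V(1))|^{1/2}=Z(1+O(\eta^{1/2}))$. Therefore, for $\phi\prec\psi_{W,t}$ with $W\le W_1$,
\[
|\mu(\phi)-\E\phi(X)|\le C_s\big(\eta^{1/4}\E\Omega+n^{-4d}\big).
\]
Since $\E\Omega=\mu(\psi_{W_1,t})$, a second application of Lemma \ref{lem:abs} completes the proof.\qed

\section{Derivation of Mott's formula}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{thm:ren}]
If $\sn=0$, then $\rho(a_0)=0$ almost surely and both sides vanish. Assume $\sn>0$.

\emph{Step 1: local weights.} Write $D_x=x_1+c_x-c_0$, where $c_y=\sum_u(u_1-y_1)p_y(u)$. By \eqref{eq:dec}, \eqref{eq:osc} and Lemma \ref{lem:loc}, the variables $\rho(a_y),\xi_y,c_y$ have all moments. They differ from their versions defined with $G^{\Lambda_k(y)}$ by $O(k^{-\infty})$ in every $L^p$ with $p<\infty$.

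By Theorem \ref{thm:shape} we may restrict the sum to $\mathcal S_L=\{x:|\gamma(x)-L|\le L^{1-\delta/2}\}$. Proposition \ref{prop:level} gives
\begin{equation}\label{eq:up}
\sup_t\,L^{1-d}\sum_{x\in\mathcal S_L}\E\psi_t(T(x))\le C .
\end{equation}
For fixed $r$ define positive measures $\mu_L$ by
\[
\mu_L(\phi)=L^{-d-1}\sum_{x\in\mathcal S_L}x_1^2\,\E\big[\rho(a_0^r)\rho(a_x^r)\,\phi(L-T(x)-\xi_0^r-\xi_x^r)\big].
\]
The summand of the theorem and that of $\mu_L(\varphi)$ differ by at most $CL^2\,\E[Z\psi_L(T(x))]$, where
\[
Z=\Big(1+\sum_{y=0,x}(|\xi_y|+|\xi_y^r|)\Big)^3\sum_{y=0,x}\Big(|\rho(a_y)-\rho(a_y^r)|+|\xi_y-\xi_y^r|+\frac{1+c_y^2}L\Big).
\]
For $k\ge r$ let $Z_k$ be the local version of $Z$ on $Q_k=\Lambda_k\cup\Lambda_k(x)$. Apply Lemma \ref{lem:dcp} to each term of $Z=Z_r+\sum_{k\ge r}(Z_{k+1}-Z_k)$, and use \eqref{eq:up}. The total error is $O(r^{-\infty})+C_r/L$.

Put $\sn_r=\E\rho(a_0^r)$, so that $\sn_r\to\sn$. By Lemma \ref{lem:dcp} and \eqref{eq:up}, the $\mu_L$ give uniformly bounded mass to unit intervals. It therefore suffices to show that every vague limit point $\mu$ of $\mu_L$ is $\sn_r^2\kappa$ times Lebesgue measure.

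\emph{Step 2: wide windows.} In $\mu_L(\psi_{W,t})$, replace $T(x)+\xi_0^r+\xi_x^r$ by $\E_{Q_r}T(x)$. By Lemma \ref{lem:loc}(iii), this costs a factor $1+O_r(1/W)$. The weights $\rho(a_0^r)\rho(a_x^r)$ are now independent of the rest and average to $\sn_r^2$. Return to $T(x)$ in the same way. Then apply Proposition \ref{prop:level}, with $b=1$ and $b=0$, to the level intervals of $\psi_{W,t}$. We get
\begin{equation}\label{eq:wide}
\lim_{W\to\infty}\ \sup_t\big|W^{-1}\mu(\psi_{W,t})-\sn_r^2\kappa\big|=0 .
\end{equation}

\emph{Step 3: no oscillation.} Let $n>r$ and let $L$ be large. Conditioning on the potential outside $A_n$ represents $\mu_L$ as a positive mixture of translates of the laws in Proposition \ref{prop:smooth}. By Lemma \ref{lem:loc}(iii), each component has exponential tails on the scale $n^d$ about its mean. So for $D\ge n^{2d}$, the components with mean in $[-D,D]$ have total weight at most $CD$.

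Discard the components with mean outside $[-n^{2d},n^{2d}]$, and call the remaining measure $\mu'$. The discarded mass on any fixed compact set tends to zero as $n\to\infty$, uniformly in $L$. Integrating Proposition \ref{prop:smooth} gives a positive measure $\sd$ with
\begin{equation}\label{eq:fin}
|\mu'(\phi)-\sd^s(\phi)|\le C\sd(\psi_{W,t})+C_rn^{-\epsilon},\qquad\phi\prec\psi_{W,t},\quad W\le n^{4\epsilon}.
\end{equation}
Take $\phi=\psi_{W,t}$ with a large fixed $W$, and use \eqref{eq:ds}. It shows that $\sd$ and $\sd^s$ give bounded mass to unit intervals, uniformly in all small $s$.

Now let $L\to\infty$, $n\to\infty$ and $s\to0$, in this order and along subsequences. Then $\mu'\to\mu$, $\sd\to\sd_*$ and $\sd^s\to\mathsf p$ vaguely, and \eqref{eq:fin} becomes
\[
|\mu(\phi)-\mathsf p(\phi)|\le C\sd_*(\psi_{W,t}),\qquad\phi\prec\psi_{W,t}.
\]
Since $(\sd^s)'+s\,\sd^s=\sd$, we have $\mathsf p'=\sd_*\ge0$. So $\mathsf p$ is a bounded nondecreasing function, and $\sd_*$ is finite. Let $t\to\pm\infty$ with $\phi=\psi_{W,t}$, and then let $W\to\infty$. By \eqref{eq:wide}, $\mathsf p(-\infty)=\mathsf p(+\infty)=\sn_r^2\kappa$. Hence $\mathsf p$ is constant, $\sd_*=0$, and $\mu=\mathsf p$.
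\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f_1,f_2$ be as in Theorem \ref{thm:two}. By \eqref{eq:Gam}, the function $\varphi(h)=\Gamma(e^h)$ is admissible in Theorem \ref{thm:ren}. For every $u>0$,
\[
\int_0^{u/2}\frac{t\,dt}{u\sqrt{u^2-4t^2}}=\frac14,
\]
so $\int\varphi=\frac14\int f_1\int f_2$.

Let $\Psi_\nu$ be the image of $\nu^{-2}L^{-d-1}\Psi$ under $(E,E')\mapsto(E/\nu,E'/\nu)$. Theorems \ref{thm:two} and \ref{thm:ren} show that these positive measures converge vaguely, off the diagonal, to $\frac14\sn^2\kappa\,de\,de'$. The set $\{e\le0<e',\ \frac12<e'-e\le1\}$ is bounded, stays away from the diagonal, and has a null boundary. By \eqref{eq:kubo},
\[
\Sigma((\nu/2,\nu])=\Big(\frac\pi4\sn^2\kappa\int_{1/2}^1u^2\,du+o(1)\Big)\nu^3\log^{d+1}(1/\nu).
\]
Summing over the intervals $(2^{-k-1}\nu,2^{-k}\nu]$, $k\ge0$, proves the theorem.
\end{proof}

\end{document}
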